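\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{maintheorem}{MAIN THEOREM}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Two Consecutive Primes in Almost All Admissible Triples, and the Density of Polignac Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pintz proved that for $k\ge 3.5\cdot10^6$ every admissible $k$-tuple has many translates which consist of almost primes and contain two consecutive primes. We show unconditionally that for almost all admissible tuples this is true as soon as $k\ge3$, and that more than $k/3$ of the components can be made prime. Consequently at least half of the multiples of $6$ are Polignac numbers. The proof combines the Maynard--Tao method with a sieve weight of variable sign and with Pascadi's estimates for Kloosterman sums.
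\end{abstract}

\section{Introduction}

Let $\HH=\{h_1,\dots,h_k\}$ be a set of non-negative integers occupying $\nu_p(\HH)$ classes modulo the prime $p$. It is \emph{admissible} if $\nu_p(\HH)<p$ for all $p$. We write $P^-(m)$ for the least prime factor of $m$, and
\[
P_\HH(n)=\prod_{i=1}^k(n+h_i),\qquad
\Sg(\HH)=\prod_p\Bigl(1-\frac{\nu_p(\HH)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-k}.
\]
The statement $\mathrm{DHL}(k,2)$ says that every admissible $k$-tuple has infinitely many translates containing two primes. Zhang \cite[2014]{Zha} proved it for $k\ge3.5\cdot10^6$, and Pintz obtained the following stronger statement, called $\mathrm{DHL}^*(k,2)$.

\begin{known}[{Pintz \cite[2013]{Pin}}]\label{A}
Let $k\ge3.5\cdot10^6$, let $\varepsilon$ be small and $N$ large. If $\HH\subset[0,\varepsilon\log N]$ is an admissible $k$-tuple, then for at least $c_2(k)\Sg(\HH)N/\log^kN$ integers $n\in[N,2N)$ the set $n+\HH$ contains two consecutive primes and $P^-(P_\HH(n))>n^{c_1(k)}$.
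\end{known}

He conjectured this for all $k\ge2$. The method of Maynard \cite[2015]{May} and Tao led to much smaller values of $k$.

\begin{known}[{Polymath \cite[2014]{Pol}}]\label{B}
$\mathrm{DHL}(50,2)$ is true. The generalized Elliott--Halberstam conjecture implies $\mathrm{DHL}(3,2)$.
\end{known}

Following work of Stadlmann \cite[2026]{Sta}, the values $k=40$ (OpenAI) and $k=35$ (Song and Yue) have been reported; see the account in \cite[2026]{LM}. Here we reach $k=3$ without any hypothesis, at the price of a sparse set of exceptional tuples. We cannot remove this set, and we do not improve the known bounds for the smallest gap occurring infinitely often.

\section{Earlier work. Statement of the results}

\subsection{Primes in different parts of a tuple}

Banks, Freiberg and Maynard \cite[2016]{BFM} divided a large admissible tuple into nine equal parts and found translates with primes in two different parts. Pintz \cite[2018]{Pin2} needed five parts. The best unconditional result that we know of is the following.

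\begin{known}[{Merikoski \cite[2020]{Mer}}]\label{C}
If a sufficiently large admissible tuple, of size divisible by $400$, is divided into four equal parts, then infinitely many of its translates have primes in two different parts.
\end{known}

These proofs use an upper bound for the number of prime pairs. To handle three parts in that way one would need a bound smaller than three times the expected number, whereas even the bound for twin primes in \cite[2025]{Pas2} has the constant $3.203$. For results under the Elliott--Halberstam conjecture see Lau \cite[2026]{Lau}. Our Main Theorem, stated in Section~\ref{s3}, handles three parts of every large admissible tuple and retains all the conclusions of Theorem~\ref{A}.

\subsection{Almost all tuples}

Let $k\ge3$. Below $c_1(k)$, $\delta(k)$ and $\varepsilon_0(k)$ are suitable positive constants. Note that $[0,H]$ contains $\gg_kH^k$ admissible $k$-tuples when $H$ is large.

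\begin{definition}
An integer $n$ is \emph{good} for the $k$-tuple $\HH$ if $n+\HH$ contains more than $k/3$ primes, two of these are consecutive primes, and $P^-(P_\HH(n))>n^{c_1(k)}$.
\end{definition}

\begin{theorem}\label{t1}
All but $O_k(H^{k-\delta(k)})$ admissible $k$-tuples in $[0,H]$ have infinitely many good integers.
\end{theorem}

In the range of Theorem~\ref{A} we also get the correct order of magnitude.

\begin{theorem}\label{t2}
Let $0<\varepsilon\le\varepsilon_0(k)$ and $\rho>0$. There is $c=c(k,\varepsilon,\rho)>0$ such that, for all large $N$, all but a proportion $\rho$ of the admissible $k$-tuples $\HH\subset[0,\varepsilon\log N]$ have at least
\[
c\,\Sg(\HH)\frac N{\log^kN}
\]
good integers in $[N,2N)$.
\end{theorem}

Thus the conclusion of $\mathrm{DHL}^*(k,2)$ holds for almost all tuples for every $k$ in Pintz's conjecture except $k=2$.

\subsection{Polignac numbers}

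A \emph{Polignac number} is an integer which is infinitely often the difference of two consecutive primes. Pintz \cite[2013]{Pin} showed that these numbers have positive lower density. Li and Ma \cite[2026]{LM} deduced from Theorem~\ref{C} that they make up at least a third of the even numbers. Our passage from large tuples to small ones is of the same kind as theirs.

\begin{theorem}\label{t3}
Let $6\mid q$ and $\delta=\delta(3)$. Then at least $M/2-O_q(M^{1-\delta/2})$ of the numbers $q,2q,\dots,Mq$ are Polignac numbers.
\end{theorem}

\section{Preparations}\label{s3}

All three theorems are consequences of the following result.

\begin{maintheorem}
Let $k\ge3$ and $K\ge K_0(k)$. There are positive constants $\varepsilon_0,c_1,c_2,N_0$, depending only on $k$ and $K$, with the following property. Let $N\ge N_0$, and let an admissible $K$-tuple $\HH\subset[0,\varepsilon_0\log N]$ be divided into parts $\HH_1,\dots,\HH_k$, each of size at least $K/(2k)$. Then for at least $c_2\Sg(\HH)N/\log^KN$ integers $n\in[N,2N)$
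\begin{itemize}
\item[\rm(i)] more than $k/3$ of the sets $n+\HH_j$ contain a prime;
\item[\rm(ii)] $P^-(P_\HH(n))>n^{c_1}$;
\item[\rm(iii)] every prime in $[n,n+\varepsilon_0\log N]$ belongs to $n+\HH$.
\end{itemize}
In particular, two consecutive primes lie in different sets $n+\HH_j$.
\end{maintheorem}

The proof uses no upper bound for prime pairs in establishing (i). We work instead with a function which is essentially
\[
\sum_{e\mid m,\ e\le m^{1/8}}\mu(e)\log\frac{m^{1/8}}e\
\sum_{d\mid m,\ d\le m^{1/2}}\mu(d)\log\frac{m^{1/2}}d.
\]
In Section~\ref{s4} we show that its positive part on composite numbers has less than $2/3$ of the mean of the whole function. In Sections~\ref{s5} and~\ref{s6} we show that its sum over $n+\HH_j$ is almost constant under a Maynard--Tao weight. Hence $n+\HH_j$ is free of primes with probability less than $2/3$.

We need three known results.

\begin{lemma}\label{l1}
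Let $\HH\subset[0,H]$ be a $K$-tuple, $1\le H\le\log N$, and $c>0$. For large $N$ the number of $n\in[N,2N)$ with $P^-(P_\HH(n))>N^c$ is $\ll_{K,c}\Sg(\HH)N/\log^KN$. Further, $\Sg(\HH)\gg_K1$ if $\HH$ is admissible, and
\[
\sum_{h\in[0,H]\setminus\HH}\Sg(\HH\cup\{h\})\ll_KH\,\Sg(\HH).
\]
\end{lemma}

\begin{proof}
The first claim is the usual upper bound sieve, and the second follows from the Euler product. Comparing Euler factors gives $\Sg(\HH\cup\{h\})\le\Sg(\HH)\prod_i|h-h_i|/\varphi(|h-h_i|)$, so the third follows from H\"older's inequality.
\end{proof}

\begin{lemma}[{Fundamental lemma, \cite[Lemma 6.3]{IK}}]\label{l2}
Let $P$ be a product of distinct primes $p\le z$, and let $u,A>1$. There are sums $\theta^\pm(m)=\sum_{d\mid m}\theta_d^\pm$, with $|\theta^\pm_d|\le1$ supported on $d\mid P$, $d\le z^u$, such that $\theta^-(m)\le1_{(m,P)=1}\le\theta^+(m)$ and
\[
\sum_d\theta_d^\pm g(d)=\bigl(1+O_A(e^{-u})\bigr)\prod_{p\mid P}(1-g(p))
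\]
for every multiplicative $g$ with $0\le g(p)\le\min(A/p,1-1/A)$.
\end{lemma}

The third is Pascadi's refinement of a theorem of Deshouillers and Iwaniec. It is Corollary~18 of \cite[2024]{Pas1} applied to the sequences of Theorem~3 of that paper; both results are restated in Section~3 of \cite[2025]{Pas2}. We have weakened the exponent $7/32$ in $\mathcal I^2$ to $1/2$. As usual $e(x)=e^{2\pi ix}$, a bar denotes an inverse modulo the denominator, and $n\sim M$ means $M<n\le2M$.

\begin{lemma}\label{l3}
Let $\Phi$ and $G$ be fixed real smooth functions of compact support in $\mathbb R$ and $(0,\infty)^2$. Let $a\ne0$ be an integer, $\beta\in\mathbb R$, $1\ll B,C,D,M,Q,R,S,|a|\ll N^{O(1)}$ and $RS\gg Q^2$. Let $(r,s)$ run through a set of coprime pairs with $r\asymp R$, $s\asymp S$. To each pair attach a number $|w_{r,s}|\le1$ and coprime integers $q_1,q_2\asymp Q$, and put
\begin{gather*}
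a_{n,r,s}=\sum_{a(l_1q_1-l_2q_2)=n}\Phi(l_1/B)\Phi(l_2/B)e((l_1-l_2)\beta),\\
\mathcal A^2=\sum_{r,s}\Bigl(\sum_{n\sim M}|a_{n,r,s}|^2+M\Bigl(\frac BQ+\frac{B^2}{Q^2}\Bigr)\Bigr),\\
T=\min_{t\in\mathbb Z^+}(t+B\|t\beta\|),\qquad
Y=\max\Bigl(1,\frac{MB}{|a|(B+Q)QT}\Bigr).
\end{gather*}
Then
\[
\sum_{r,s}w_{r,s}\sum_{n\sim M}a_{n,r,s}\sum_{\substack{c,d\\(rd,sc)=1}}G\Bigl(\frac cC,\frac dD\Bigr)e\Bigl(\pm n\frac{\overline{rd}}{sc}\Bigr)\ll N^{o(1)}\mathcal A\,\mathcal I,
\]
where
\[
\mathcal I^2=D^2MR+\Bigl(1+\frac{C^2}{R^2SY}\Bigr)^{1/2}CS(C+DR)(RS+M).
\]
\end{lemma}

\section{A sieve weight of variable sign}\label{s4}

A \emph{type} is a finite multiset $u$ of positive numbers, called its parts. It models the logarithms of the prime factors of an integer. Let $\omega(u)$ be the number of parts and $|u|$ their sum, the \emph{size} of $u$. For a function $f$ on types put
\[
\av f_y=\sum_{j\ge1}\frac1{j!}\int_{u_1+\dots+u_j=y}f(u)\frac{du_1\cdots du_{j-1}}{u_1\cdots u_j}.
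\]
A condition after a semicolon restricts the integration. Let
\[
\kappa(t)=\kappa_u(t)=\sum_{v\subseteq u}(-1)^{\omega(v)}(t-|v|)_+ .
\]
If $\omega(u)\ge2$, the same sum without positive parts is zero. Hence in this case $\kappa_u$ vanishes outside $(0,|u|)$, and passing to complements gives
\begin{equation}\label{refl}
\kappa_u(|u|-t)=(-1)^{\omega(u)}\kappa_u(t).
\end{equation}
This is the classical symmetry $d\leftrightarrow m/d$. For a systematic use of such continuous models in sieve theory see Ford and Maynard \cite[2024]{FM}. The next lemma is a continuous form of Graham's mean value theorem \cite[1978]{Gra}.

\begin{lemma}\label{l4}
For $\sigma,\tau,y>0$ we have $\av{\kappa(\sigma)\kappa(\tau)}_y=\min(\sigma,\tau,y)$. If $\sigma\le\tau\le y/2$, then
\begin{equation}\label{par}
\av{\kappa(\sigma)\kappa(\tau);\omega\text{ even}}_y=\frac\sigma2,\qquad
\av{\kappa(\sigma)\kappa(\tau);\omega\ge3\text{ odd}}_y=\frac\sigma2-\frac{\sigma\tau}y.
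\end{equation}
\end{lemma}

\begin{proof}
The Laplace transform of $\kappa_u$ is $\widehat\kappa(s)=s^{-2}\prod_i(1-e^{-su_i})$. For $\Re s,\Re t,z>0$, Frullani's formula gives
\begin{align*}
\int_0^\infty\av{\widehat\kappa(s)\widehat\kappa(t)}_ye^{-zy}dy
&=\frac1{s^2t^2}\Bigl(\exp\int_0^\infty e^{-zv}(1-e^{-sv})(1-e^{-tv})\frac{dv}v-1\Bigr)\\
&=\frac1{stz(s+t+z)},
\end{align*}
which is the triple Laplace transform of $\min(\sigma,\tau,y)$. Taking $t=\bar s$ and using Plancherel's theorem, we see that $\av{\kappa(\sigma)^2}_ye^{-2\sigma\Re s-zy}$ is integrable. Fubini's theorem therefore applies, and the first identity holds almost everywhere. By homogeneity it holds for every $y$ and almost all $\sigma,\tau$. It follows that the averages of $\kappa$ over intervals shrinking to $\sigma$ converge in $L^2$. Their pointwise limit is $\kappa(\sigma)$, so the identity holds everywhere.

The type with one part contributes $\sigma\tau/y$ when $\sigma,\tau\le y$. Remove it, and use the identity at $(\sigma,\tau)$ and $(\sigma,y-\tau)$ together with \eqref{refl}. This gives \eqref{par}.
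\end{proof}

From now on $\av\cdot$ means $\av\cdot_8$.

\begin{lemma}\label{l5}
We have $\av{\kappa(1)\kappa(4)}=1$ and $\av{(\kappa(1)\kappa(4))_+;\omega\ge2}<0.6663$.
\end{lemma}

\begin{proof}
The first claim is contained in Lemma~\ref{l4}. In this proof put $X=\kappa(1)$ and $Y=\kappa(4)/2$. The type with one part contributes $1/2$ to $\av{2XY}$, and the types $\{a,8-a\}$ contribute
\[
E=\int_0^4\frac{\min(a,1)}{8-a}\,da=8\log\tfrac87-1+\log\tfrac74=0.62786\ldots
\]
By \eqref{refl}, $Y=0$ if $\omega\ge3$ is odd. If $\omega\ge4$ is even and $u'$ is $u$ with its largest part $u_1$ removed, then \eqref{refl} gives $Y=-\kappa_{u'}(4-u_1)$. So it remains to consider the set $\ZZ$ of types with $\omega$ even and $u_1<4$. For a type $u_1\ge\dots\ge u_4$ in $\ZZ$ we have $u_3\ge4-u_1$, whence
\begin{equation}\label{four}
Y=-\min(u_4,4-u_1).
\end{equation}

By Lemma~\ref{l4},
\[
\av{2XY;\ZZ}=\tfrac12-E,\qquad
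\av{Y^2;\ZZ}=\frac12-\frac14\int_0^4\frac{a\,da}{8-a}=\tfrac32-2\log2=0.11370\ldots
\]
Lemma~\ref{l4} and \eqref{refl} also show that $b(y)=\av{\kappa(1)^2;\omega\text{ odd}}_y$ equals $y$, $(3-y)/2$ and $1/2$ on $(0,1]$, $[1,2]$ and $[2,\infty)$ respectively. Removing the even types with a part $8-y\ge4$, we get
\[
\av{X^2;\ZZ}=\frac12-\int_0^4\frac{b(y)\,dy}{8-y}=1-8\log\tfrac87+\tfrac52\log\tfrac76-\tfrac12\log\tfrac32=0.11439\ldots
\]
Since $4(XY)_+=(X+Y)^2-(|X|-|Y|)^2$, these values give
\begin{equation}\label{base}
\av{(2XY)_+;\omega\ge2}<0.678-\tfrac12\Delta,\qquad\Delta=\av{(|X|-|Y|)^2;\ZZ}.
\end{equation}
We prove $\Delta>0.0234$ by adding the contributions of seven disjoint sets.

Call a part \emph{large} if it exceeds $1$. Let $\ell$ be the number of large parts, let $m$ be the type formed by the others, and let $x=|m|$. Then $X=\kappa_m(1)$. The types of size $y\ge\ell$ consisting of $\ell=1,2,3$ large parts have total measure
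\[
\frac1y,\qquad\frac{\log(y-1)}y,\qquad\frac{I(y)}y,\qquad\text{where } I(y)=\int_2^{y-1}\frac{\log(t-1)}t\,dt.
\]
If $\omega(m)\ge2$ and $\omega(u)$ is even, then by \eqref{refl}
\begin{equation}\label{split}
Y=\sum_{\{v,v'\}}(-1)^{\omega(v)}\kappa_m(4-|v|),
\end{equation}
the sum being over unordered divisions of the large parts into two sets $v,v'$.

For $\ell=4$ and $x\le2$ write the large parts as $2-x/4+(\pm\xi_1\pm\xi_2\pm\xi_3)/2$, with an even number of minus signs. The Jacobian is $1/2$. Put $R=2-x/2$ and let $\mathcal O$ be the octahedron $\sum|\xi_i|\le R$. On $\mathcal O$ all four parts lie in $[1,3-x/2]$. By the inequality of the means, our measure dominates the uniform measure on $\mathcal O$ of total mass
\[
W(x)=\frac{R^3}{36(2-x/4)^4}.
\]
For a uniform point of $\mathcal O$, the events $|\xi_1|>t$ and $\min(|\xi_1|,|\xi_2|)>t$ have probabilities $(1-t/R)_+^3$ and $(1-2t/R)_+^3$. The three divisions into pairs contribute $\sum_i\kappa_m(x/2+\xi_i)$ to \eqref{split}, and on $\mathcal O$ no other division contributes.

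The integrals below were evaluated by Simpson's rule and rounded down.

\smallskip
(a) \emph{$m$ empty, $\ell=4$.} Here $X=1$. Use \eqref{four}, first for $u_1=4-t>3$ and then on $\mathcal O$, where $|Y|=2-\frac12\sum|\xi_i|$. The contribution is at least
\[
\int_0^1\frac{(1-t)^2I(4+t)}{16-t^2}\,dt+\frac{W(0)}{10}>0.00437+0.00138.
\]

(b) \emph{$m=\{a\}$, $\ell=3$.} Take $u_1=4-t$ with $0<t<a$. Then $|X|-|Y|=a-t=:s$, and the other two large parts have sum $4-s$. Integrating first over $t\in(0,1-s)$, we obtain
\[
\int_0^1\frac{s^2\log(3-s)}{16-s^2}\log\frac4{s(3+s)}\,ds>0.00752.
\]

(c) \emph{$\omega(m)\ge2$, $x\le1$, $2\le\ell\le4$.} Here $X=0$, so we integrate $Y^2$. If a single large part contributes to \eqref{split}, it exceeds $4-x\ge3$, and then no other division contributes. Thus cross terms occur only between divisions into pairs.

In a diagonal term let the two sets have sizes $4-t$ and $4-t'$, where $t+t'=x$. By \eqref{par}, the integral of $\av{\kappa(t)^2}_x$ over $0<t<x$ is $x^2/8$ for even $\omega(m)$ and $x^2/24$ for odd $\omega(m)\ge3$. We symmetrize in $t,t'$ and use
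\begin{gather*}
(4-t)(4-t')\le(4-x/2)^2,\qquad(3-t)(3-t')\ge9-3x,\\
\log(3-t)\log(3-t')\ge\log3\,\log(3-x),
\end{gather*}
and the convexity of $I$ on $[3,4]$. The divisions $1+1$, $1+2$, $2+2$ and $1+3$ give at least
\[
\int_0^1\frac{x^2}{(4-\frac x2)^2}\Bigl(\frac1{16}+\frac{\log(9-3x)}{48}+\frac{\log3\,\log(3-x)}{16}+\frac{I(4-\frac x2)}8\Bigr)dx>0.00420.
\]
By \eqref{par} and \eqref{refl}, each of the six cross terms has integral $\frac12\bigl(\frac x2-\max(|\xi_i|,|\xi_j|)\bigr)_+$ over $m$. This is non-negative, so we may restrict to $\mathcal O$. We get at least
\[
\int_0^13W(x)\int_0^{x/2}\Bigl(\frac{6t^2}{R^2}-\frac{6t^3}{R^3}\Bigr)dt\,dx
=\int_0^1\frac{x^3(16-7x)}{384(2-x/4)^4}\,dx>0.00063.
\]

(d) \emph{$m=\{a,b\}$, $x>1$, $\ell=2$.} Let $\mathcal T$ be the region $a<b<1<a+b$. Here $\kappa_m(t)=\min(t,a,x-t)_+$, so $X=x-1$. Also $|Y|=\min(a,t)$, where $u_1=4-t$ and $0<t<x/2$. Integration over $t$ gives at least
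\[
\iint_{\mathcal T}\Bigl(\frac{(x-1)^3+(1-b)^3}3+\frac{(1-b)^2(b-a)}2\Bigr)\frac{da\,db}{ab(4-x/2)^2}>0.00184.
\]

(e) \emph{$m=\{a,b\}$, $x>1$, $\ell=4$.} The uniform mean of $Y$ on $\mathcal O$ is
\[
\overline Y=3a-\frac{3R}4\Bigl[\Bigl(1-\frac{b-a}{2R}\Bigr)^4-\Bigl(1-\frac x{2R}\Bigr)^4\Bigr].
\]
By Cauchy's inequality the contribution is at least
\[
\iint_{\mathcal T}W(x)\bigl(\overline Y-x+1\bigr)_+^2\,\frac{da\,db}{ab}>0.00205.
\]

(f) \emph{$m=\{a\}$, $\ell=5$.} Here $X=a$. Pairing complementary sets gives $Y=3a-\sum_v\min(a,|v|-4+a)_+$, where $v$ runs over the ten pairs of large parts. On the simplex of large parts our measure dominates the uniform measure of mass $(3-a)^4(5/(8-a))^5/2880$. For a uniform point and $0\le s\le1$, the probability of $|v|>2+(3-a)(1-s)$ is $4s^3-3s^4$. Hence each of the ten terms has mean
\[
c(a)=(3-a)\Bigl[s^4-\tfrac35s^5\Bigr]_{s=(1-a)/(3-a)}^{s=1/(3-a)},
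\]
and the contribution is at least
\[
\int_0^1\frac{(3-a)^4}{2880}\Bigl(\frac5{8-a}\Bigr)^5\bigl(2a-10c(a)\bigr)_+^2\,\frac{da}a>0.00092.
\]

(g) \emph{$\omega(m)\ge3$ odd, $1<x<2$, $\ell=3$, $u_1<4-x$.} Here $Y=0$ by \eqref{split}. The large parts range over a triangle of measure at least $9(2-x)^2/(8-x)^3$. Further, $\av{\kappa(1)^2;\omega\ge3\text{ odd}}_x=(x-1)(2-x)/(2x)$, and types having a large part contribute nothing to this expression. We get at least
\[
\int_1^2\frac{9(x-1)(2-x)^3}{2x(8-x)^3}\,dx>0.00057.
\]

\smallskip
The sum of these lower bounds is $0.02348$, so the lemma follows from \eqref{base}.
\end{proof}

\section{Correlations of divisor sums}\label{s5}

Fix a smooth $\phi\ge0$ supported in $(1,2)$ with $\int\phi=1$. The reduction to Kloosterman sums in the next proof follows Deshouillers and Iwaniec \cite[1984]{DI}; compare also Matom\"aki \cite[2022]{Mat}.

\begin{lemma}\label{l6}
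Let $0<\eta\le1/40$ and let $\varepsilon_1=\varepsilon_1(\eta)>0$ be small enough. Let $h,h'\in[0,\log N]$ be distinct integers, $q\le N^{\varepsilon_1}$ and $b\in\mathbb Z$. For any bounded coefficients,
\[
\sum_{e,e',d,d'}\alpha_e\alpha'_{e'}\beta_d\beta'_{d'}
\Biggl(\sum_{\substack{n\equiv b\ (q)\\ ed\mid n+h,\ e'd'\mid n+h'}}\phi\Bigl(\frac nN\Bigr)-\frac N{qede'd'}\Biggr)\ll N^{1-2\varepsilon_1},
\]
where $e,e'\le N^{1/8-\eta}$, $d,d'\le N^{1/2-\eta}$, and $ed$, $e'd'$, $q$ are pairwise coprime.
\end{lemma}

\begin{proof}
Write $U\lesssim V$ for $U\ll N^{O(\varepsilon_1)}V$, with an absolute constant in the exponent. It suffices to show that the sum is $\lesssim N^{1-\eta}$. We may replace $\phi(n/N)$ by $\phi((n+h)/N)$.

Put $c=d'$ and $a=h-h'$. Restrict to $e\sim E$, $e'\sim E'$, $d\sim D$, $c\sim C$, fix the four variables modulo $q$, and put $P=EE'$. Colour the primes red or blue independently at random. If $(e,e')=1$, the probability that all primes of $e$ are red and all primes of $e'$ are blue is $2^{-\omega(e)-\omega(e')}$, where $\omega$ counts distinct prime factors. At a cost of $N^{o(1)}$ we may therefore assume that every $e$ which occurs is coprime to every $e'$ which occurs.

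Apply Poisson summation to $n+h$ modulo $Z=qede'c$. The zero frequency cancels the main term. The frequency $l$ gives
\[
\int\phi\Bigl(\frac{yZ}N\Bigr)e\Bigl(l\beta+al\frac{\overline{qed}}{e'c}\Bigr)dy,\qquad\beta=\frac{b'}q-y,
\]
where $b'$ depends only on the fixed residue classes. We split $l$ into smooth dyadic ranges $|l|\asymp B$. Only
\[
1\ll B\lesssim B_0:=PCD/N\le P
\]
need be considered. We have $y\asymp N/(qPCD)$, so $T\le q+Bqy\lesssim1$ in the notation of Lemma~\ref{l3}. Separate the variables in $\phi$ by Mellin inversion, and apply Cauchy's inequality in $c,d$ with a smooth majorant $G$. It remains to prove
\begin{equation}\label{goal}
\sum_{c,d}G\Bigl(\frac cC,\frac dD\Bigr)\Biggl|\sum_{\substack{e,e',l\\(qed,e'c)=1}}\alpha_e\alpha'_{e'}\Phi\Bigl(\frac lB\Bigr)e\Bigl(l\beta+al\frac{\overline{qed}}{e'c}\Bigr)\Biggr|^2\lesssim PB_0N^{1-2\eta}.
\end{equation}

Expand the square and put
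\begin{gather*}
g=(e_1,e_2)(e_1',e_2'),\qquad q_1=e_2e_2'/g,\qquad q_2=e_1e_1'/g,\\
r=q[e_1,e_2],\qquad s=[e_1',e_2'],\qquad n=a(l_1q_1-l_2q_2).
\end{gather*}
Because of the colouring, $(q_1,q_2)=1$ and the coprimality conditions become $(rd,sc)=1$. The phase is $(l_1-l_2)\beta+n\overline{rd}/(sc)$. By the divisor bound the terms with $n=0$ contribute $\lesssim CDBP$, which is acceptable.

In the other terms restrict the two greatest common divisors to dyadic ranges, with $g\asymp g_0$. Then
\[
Q=P/g_0,\qquad R\lesssim E^2,\qquad S\ll E'^2,\qquad RS\asymp qP^2/g_0\gg Q^2.
\]
There are $O(P^2/g_0)$ quadruples $(e_1,e_2,e_1',e_2')$. We split them into $N^{o(1)}$ families, in each of which $(r,s)$ determines the quadruple. Restrict to $|n|\sim M=\vartheta BQ$. Then $\vartheta\lesssim1$ and $M\lesssim RS$. For each quadruple there are $O(B+\vartheta B^2)$ possible pairs $(l_1,l_2)$, and each $n$ arises $O(1+B/Q)$ times. Hence in Lemma~\ref{l3}
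\[
\mathcal A^2\lesssim\frac{P^2}{g_0}(B+\vartheta B^2)\Bigl(1+\frac BQ\Bigr)\lesssim P^2(B+\vartheta B^2),\qquad
Y\gtrsim\max\Bigl(1,\frac{\vartheta B^2}P\Bigr).
\]
Consequently $\mathcal A^2\lesssim P^2B_0^2$ and $\mathcal A^2Y^{-1/2}\lesssim P^{5/2}B_0$. Moreover
\[
\mathcal I^2\lesssim D^2P^2E^2+C^2E^2E'^4+CDP^4+C^3E'^3+C^2DP^2E'Y^{-1/2}.
\]
The first four terms are $\ll N^{2-5\eta}$. The last one contributes to $\mathcal A^2\mathcal I^2$ an amount
\[
\lesssim P^{9/2}B_0C^2DE'=P^2B_0^2\cdot NCP^{3/2}E'\ll P^2B_0^2N^{2-5\eta}.
\]
Thus Lemma~\ref{l3} gives \eqref{goal}.
\end{proof}

\section{Proof of the Main Theorem}\label{s6}

\subsection{The auxiliary function}

Put $\delta_0=10^{-10}$, $\LL=\frac18\log N$ and $t_d=(\log d)/\LL$. The type of an integer is the multiset of the numbers $t_p$ for its prime factors $p$.

By Lemma~\ref{l4}, $\kappa(t)$ is continuous in $L^2$. By Lemma~\ref{l5} we may therefore fix a small $\eta$ with the following property. If $\sigma=1-8\eta$, $\tau=4-8\eta$ and $\alpha>0$ is small enough, then the function $f$, equal to $\kappa(\sigma)\kappa(\tau)$ when all parts exceed $\alpha$ and to zero otherwise, satisfies
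\begin{equation}\label{fprop}
|\av f-1|\le\delta_0,\qquad\av{f_+;\omega\ge2}<0.6663.
\end{equation}
Let $\varepsilon_1$ be given by Lemma~\ref{l6}. We take $\alpha<\varepsilon_1$ sufficiently small, \emph{independently of $K$}, and put $z=e^{\alpha\LL}$. Define
\begin{gather*}
\nu^*(m)=\sum_{ed\mid m}\mu(e)\mu(d)(\tau-t_d)_+\sum_{g\mid d}\mu(g)(\sigma-t_e-t_g)_+,\\
\nu(m)=\nu^*(m)1_{P^-(m)>z},
\end{gather*}
where $e\le N^{1/8-\eta}$ and $d\le N^{1/2-\eta}$ are squarefree with no prime factor $\le z$. For squarefree $m$, the number $\nu(m)$ is the value of $f$ at the type of $m$. Non-squarefree $m$ with $P^-(m)>z$ will be negligible throughout.

We have $|\nu^*|\le\nu^\dagger$, where $\nu^\dagger(m)=4\sum_{ed\mid m}\sum_{g\mid d}1$ with the same ranges. In particular $\nu(m)\ll_\alpha1$ for $m\le3N$. The formula $y_+=\frac1{2\pi i}\int_{(1)}e^{sy}s^{-2}ds$ separates $e$ from $d$ in $\nu^*$. So Lemma~\ref{l6} applies to both $\nu^*$ and $\nu^\dagger$.

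\subsection{Mean values}

Let $K$ be fixed and $N\to\infty$. All estimates are uniform over admissible $K$-tuples $\HH\subset[0,\log N]$. Put $w=\exp\sqrt{\log N}$, $V=\prod_{p\le w}(1-1/p)$ and
\[
\EE A=\frac{\LL^K}{\Sg(\HH)N}\sum_{P^-(P_\HH(n))>w}\phi(n/N)A(n).
\]
For a smooth compactly supported $F$ let $\Lambda_F(m)=\sum\mu(d)F(t_d)$, summed over $d\mid m$ with no prime factor $\le w$. As in \cite[2014]{Pol}, consider finite sums
\[
\psi(n)=\sum_l\prod_{i=1}^K\Lambda_{F_{l,i}}(n+h_i),\qquad
\mathcal F(t_1,\dots,t_K)=\sum_l\prod_{i=1}^K\bigl(-F_{l,i}'(t_i)\bigr).
\]
We assume that on $[0,\infty)^K$ each product $\prod_iF_{l,i}(t_i)$ is supported in $\sum t_i\le\alpha/2$. With all variables non-negative, put
\[
J=\int\mathcal F^2,\qquad J_i=\int\Bigl(\int\mathcal F\,dt_i\Bigr)^2,\qquad J_{ij}=\int\Bigl(\iint\mathcal F\,dt_i\,dt_j\Bigr)^2.
\]

\begin{lemma}\label{l7}
For $i\ne j$ and fixed $0<c<1/2$ we have
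\begin{align}
\EE\psi^2&=J+o(1),\label{m0}\\
\EE\psi^21_{P^-(P_\HH(n))\le N^c}&\ll_\psi c^2+o(1),\label{m1}\\
\EE\psi^2\nu(n+h_i)&=\av fJ_i+o(1),\label{m2}\\
\EE\psi^2\nu(n+h_i)_+1_{n+h_i\text{ composite}}&=\av{f_+;\omega\ge2}J_i+o(1),\label{m3}\\
\EE\psi^2\nu(n+h_i)^2&=\av{f^2}J_i+o(1),\label{m4}\\
\EE\psi^2\nu(n+h_i)\nu(n+h_j)&\le(1+4\delta_0)J_{ij}+o(1).\label{m5}
\end{align}
\end{lemma}

\begin{proof}
Call $A(m)=\sum_{d\mid m}\lambda_d$ a \emph{divisor sum of level $D$} if $\lambda_d$ is divisor-bounded and supported on $d\le D$ with no prime factor $\le w$. Put $\mm(A)=V\LL\sum_d\lambda_d/d$. We claim that
\begin{equation}\label{ind}
\EE\prod_{i=1}^KA_i(n+h_i)=\prod_{i=1}^K\mm(A_i)+o(1)
\end{equation}
in each of two cases:
\begin{itemize}
\item the product of the levels is at most $N^{3/4}$;
\item two of the $A_i$ have the form $\theta\nu^*$ or $\theta\nu^\dagger$, where $\theta$ has level $N^{\varepsilon_1/4}$ and involves only primes $\le z$, and the product of the other levels is at most $z$.
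\end{itemize}

To see this, replace the condition $P^-(P_\HH(n))>w$ by the upper weight of Lemma~\ref{l2}, of level $N^{\varepsilon_1/4}$, and expand. The remainder terms save a power of $N$. This is trivial in the first case. In the second it is Lemma~\ref{l6}, with $q$ comprising all primes $\le z$ in the modulus. In the main term the primes $\le w$ give $\Sg(\HH)V^K(1+O(\LL^{-C}))$ for every $C$. The divisors attached to different $h_i$ must be coprime, and dropping this condition costs $O(\LL^{O(1)}/w)$. To bound the error made in the initial replacement, repeat the computation with the difference of the upper and lower weights, with $\nu^\dagger$ in place of $\nu^*$, and with all other coefficients of the $A_i$ replaced by their absolute values. The result is $O(\LL^{-C})$. This proves \eqref{ind}.

Next we recall the usual evaluation
\begin{equation}\label{sel}
\mm(\Lambda_F\Lambda_G)=\int_0^\infty F'G'+o(1).
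\end{equation}
Write $F(t)=\int\widetilde F(\xi)e^{-(1+i\xi)t}d\xi$ with rapidly decreasing $\widetilde F$, and similarly for $G$. With $s=(1+i\xi)/\LL$ and $s'=(1+i\xi')/\LL$, the sum over divisors becomes
\[
\prod_{p>w}\bigl(1-p^{-1-s}-p^{-1-s'}+p^{-1-s-s'}\bigr)=(1+o(1))\frac{ss'}{V(s+s')}
\]
for $|\xi|,|\xi'|\le\LL^{1/4}$. The other frequencies are negligible, and \eqref{sel} follows. Inserting the condition $p\mid m$ replaces one Euler factor by $(1-p^{-s})(1-p^{-s'})/p$. Hence $\mm(1_{p\mid m}\Lambda_F\Lambda_G)\ll t_p^2/p$. Now \eqref{ind} gives \eqref{m0} and, on summing over $w<p\le N^c$, also \eqref{m1}.

If $P^-(n+h_i)>z$, then $\Lambda_{F_{l,i}}(n+h_i)=F_{l,i}(0)$. Let $\psi_i$ be the result of this substitution in $\psi$, and define $\psi_{ij}$ likewise. In \eqref{m2}--\eqref{m4} we may replace $\psi$ by $\psi_i$. The remaining factor is a continuous function of the type of $n+h_i$, for each of the boundedly many possible numbers of parts. Since $\psi_i^2\ge0$, Weierstrass' theorem reduces us to polynomials in the parts, that is, to convolutions of sequences $t_p^{\,r}1_{p>z}$ supported on primes. These satisfy the Bombieri--Vinogradov theorem (Motohashi \cite[1976]{Mot}). By the prime number theorem, such a function $f_1$ of the type has sum $(\av{f_1}+o(1))N/\LL$ against $\phi(m/N)$. The computation leading to \eqref{ind}, applied to the other $K-1$ components, now gives \eqref{m2}--\eqref{m4}.

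For \eqref{m5} let $\theta^\pm$ be the weights of Lemma~\ref{l2} for the primes in $(w,z]$, of level $N^{\varepsilon_1/4}$. Thus $u=2\varepsilon_1/\alpha$. By Mertens' theorem,
\[
\mm(\theta^+\nu^\dagger)\ll\alpha^{-4},\qquad\mm((\theta^+-\theta^-)\nu^\dagger)\ll\alpha^{-4}e^{-u},
\]
with absolute constants. We also have $|\nu-\theta^+\nu^*|\le(\theta^+-\theta^-)\nu^\dagger$ and $|\nu|\le\theta^+\nu^\dagger$. The first case of \eqref{ind}, with $K=1$, therefore gives
\[
\mm(\theta^+\nu^*)=\av f+O(\alpha^{-4}e^{-u})+o(1).
\]
Replace $\psi$ by $\psi_{ij}$ in \eqref{m5}. The same inequalities and the second case of \eqref{ind} show that its left side is
\[
\bigl(\av f^2+O(\alpha^{-8}e^{-2\varepsilon_1/\alpha})\bigr)J_{ij}+o(1).
\]
The implied constant is absolute, so \eqref{m5} holds for small $\alpha$.
\end{proof}

\subsection{Completion of the proof}

Let $a=K^{-1}(\log K)^{-3/2}$. Let $g(t)$ be a positive multiple of $1/t$ on $[a,\alpha/8]$ and zero elsewhere, normalized by $\int g^2=1$. As $K\to\infty$,
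\[
K\int tg(t)^2dt\sim(\log K)^{-1/2},\qquad K\gamma\sim(\log K)^{1/2},\quad\text{where }\gamma=\Bigl(\int g\Bigr)^2.
\]
Following Maynard \cite[2015]{May}, consider $\prod_ig(t_i)$ restricted to $\sum t_i\le\alpha/4$. For independent $t_i$ with density $g^2$, Markov's inequality shows that $\sum t_i\le\alpha/8$ with probability tending to $1$. So for this function
\begin{equation}\label{JJ}
J\to1,\qquad J_i/\gamma\to1,\qquad\limsup J_{ij}/\gamma^2\le1\qquad(K\to\infty),
\end{equation}
uniformly in $i,j$. For each $K$ these quantities are continuous in $L^2$ on the simplex. Hence we can choose $\mathcal F$ of the form used in Lemma~\ref{l7} so that \eqref{JJ} still holds.

Regard $\EE_\psi A=\EE(\psi^2A)/\EE\psi^2$ as an expectation. For a part $\HH_j$ put
\[
U=\frac1{\gamma|\HH_j|}\sum_{h\in\HH_j}\nu(n+h).
\]
Since $\gamma|\HH_j|\to\infty$ and $f$ does not depend on $K$, the diagonal terms of $\EE_\psi U^2$ are small by \eqref{m4}. Thus \eqref{fprop}, \eqref{m2}, \eqref{m5} and \eqref{JJ} give
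\[
\EE_\psi(U-1)^2\le10\delta_0
\]
for $K\ge K_0(k)$ and large $N$. Let $\chi$ be the indicator of the event that $n+\HH_j$ contains no prime. By \eqref{m3} and \eqref{fprop}, $\EE_\psi(\chi U)<0.6664$. Hence
\begin{equation}\label{third}
\EE_\psi\chi\le\EE_\psi(\chi U)+\sqrt{10\delta_0}<0.6665.
\end{equation}
The expected number of parts containing a prime therefore exceeds $0.3335k$. It follows that (i) has probability at least $0.3335-1/3=1/6000$.

By \eqref{m1} we may choose $c_1$ so small that (i) and $P^-(P_\HH(n))>N^{2c_1}$ hold together with probability at least $10^{-4}$. For such $n$ we have (ii), and $\psi(n)\ll_K1$. So there are $\gg_K\Sg(\HH)N/\log^KN$ of them. By Lemma~\ref{l1}, the number of them for which (iii) fails is
\[
\ll_K\frac N{\log^{K+1}N}\sum_{h\in[0,\varepsilon_0\log N]\setminus\HH}\Sg(\HH\cup\{h\})\ll_K\varepsilon_0\Sg(\HH)\frac N{\log^KN}.
\]
Taking $\varepsilon_0$ small proves the Main Theorem.\qed

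\section{Almost all tuples}

Fix $t$ with $K=kt\ge K_0(k)$, and take $c_1(k)$ and $\varepsilon_0(k)$ from the Main Theorem. Sort the admissible $k$-tuples into $O_k(1)$ \emph{classes}, according to the set of residues they occupy modulo $\prod_{p\le K}p$.

A \emph{box} in a family of $k$-tuples is a collection of disjoint $t$-element sets $\HH_1,\dots,\HH_k$ such that every choice of one element from each set gives a member of the family. If the family lies in one class, then $\HH_1\cup\dots\cup\HH_k$ is admissible, so the Main Theorem applies to it. Every $n$ which it provides is good for some tuple of the box. Indeed, choose the two consecutive primes lying in different parts, a prime from each other part containing one, and any element from each remaining part.

\begin{proof}[Proof of Theorem~\ref{t1}]
By what we have just said, the tuples of a given class which have only finitely many good integers contain no box. By a theorem of Erd\H os \cite[1964]{Erd}, a $k$-uniform hypergraph on $H+1$ vertices without a box has $O(H^{k-1/t^{k-1}})$ edges. So we may take $\delta(k)=t^{1-k}$.
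\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Put $H=\varepsilon\log N$. Implied constants may depend on $k,\varepsilon,\rho$, but not on $c$. Call a tuple bad if it has fewer good integers than claimed, and suppose that a proportion at least $\rho$ is bad. Then some class contains $\gg H^k$ bad tuples. By supersaturation (Erd\H os and Simonovits \cite[1983]{ES}), such a hypergraph contains $\gg H^K$ boxes.

Let $\mathcal N$ be the set of $n\in[N,2N)$ which are good for some bad tuple. Let $r(n)$ count the $h\in[0,H]$ with $P^-(n+h)>N^{c_1}$. Applying the Main Theorem to each box, we find
\[
\sum_{n\in\mathcal N}r(n)^K\gg H^K\frac N{\log^KN}\gg N.
\]
Repeated use of Lemma~\ref{l1} gives $\sum_{N\le n<2N}r(n)^{2K}\ll N$. Hence $|\mathcal N|\gg N$ by Cauchy's inequality. On the other hand, Lemma~\ref{l1} also gives
\[
|\mathcal N|\le\frac{cN}{\log^kN}\sum_{\HH\text{ bad}}\Sg(\HH)\ll cN.
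\]
This is a contradiction when $c$ is small.
\end{proof}

\section{Polignac numbers}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $\mathcal B$ be the set of $1\le m\le M$ for which $qm$ is not a Polignac number. Suppose that $|\mathcal B|\ge M/2+2D$ for an integer $D\ge1$. Each of the $D$ largest elements $b$ of $\mathcal B$ has at least $M/2+D$ elements of $\mathcal B$ below it. So there are at least $2D$ values of $a$ with $a,b-a\in\mathcal B$.

For each such pair and each $0\le h\le M$, the triple $\{h,h+qa,h+qb\}$ is admissible, because $6\mid q$. It has only finitely many good integers, because none of its differences is a Polignac number. Theorem~\ref{t1} gives $D^2M\ll_qM^{3-\delta}$, as required.
\end{proof}

\section{Can the case $k=2$ be reached?}

Pintz's full conjecture contains the twin prime conjecture. To treat even almost all pairs by our argument, one would need a constant below $1/2$ in \eqref{third}. By \eqref{par}, half of the mean of any product $\kappa(\sigma)\kappa(\tau)$ with $\sigma,\tau\le4$ comes from types with an even number of parts. So no weight of this kind can give such a constant. This is an instance of the parity obstruction discussed in \cite[2014]{Pol}.

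\end{document}
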